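\documentclass[leqno]{amsart}
\usepackage{amsmath, amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\cO}{{\mathcal O}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bC}{{\mathbf C}}
\newcommand{\bk}{{\mathbf k}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}
\title[Noether-type inequalities under degenerations]
{Noether-type inequalities for twisted canonical bundles under degenerations}
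\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a projective manifold fibred over a curve $C$ with $n$-dimensional fibers, and let $H$ be very ample.
We prove that the degree of the direct image of $K_{X/C}((n+1)H)$ is at least $1/(n+2)!$ times the total Milnor
number of the singular fibers. The constant is optimal. For isolated singularities, the inequality says that the
Quillen metric has non-negative total curvature. For a single manifold, we prove that the twisted Hodge numbers
dominate the Eulerian distribution in convex order. It follows that all Chern numbers and Betti numbers of a
projective $n$-fold are bounded linearly by $h^{0}(K_{X}+(n+1)H)$. When the cotangent bundle is globally generated,
we obtain in every dimension the sharp inequality $|\chi_{\rm top}(X)|\leq (n+1)!\,\chi(K_{X})$ and the
Miyaoka-Yau type inequality $K_{X}^{n}\leq C_{n}\,\chi(K_{X})$.
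The proofs compare two filtrations of a module of differential operators in positive characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $\pi\colon X\to C$ be a surjective holomorphic map from a connected projective manifold of dimension
$n+1\geq2$ to a compact Riemann surface. Write $\Sigma_{\pi}$ for its critical locus and set
$C^{o}=C\setminus\pi(\Sigma_{\pi})$. We call a line bundle $H$ on $X$ {\em $\pi$-immersive} if it is globally
generated and $(\Phi_{|H|},\pi)\colon X\to\bP^{N}\times C$ has injective differential everywhere.
Very ample bundles have this property, and so does $\cO(1)$ on a submanifold of $\bP^{N}\times C$.
Fix such an $H$ and set
$$
V_{m}=\pi_{*}K_{X/C}(mH),\qquad \lambda_{m}=\det V_{m}\qquad(m\geq1).
$$
The higher direct images vanish, so $\lambda_{m}$ is the determinant of the cohomology.

Suppose for the moment that $\Sigma_{\pi}$ is finite and the fibers are connected. Give $X$ a K\"ahler metric and
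$H$ a Fubini-Study metric. Yoshikawa \cite[Ths.\,0.1, 0.3]{Y26} proved that, near a critical value $s=0$,
the logarithm of the analytic torsion of $K_{X_{s}}(mH)$ is $\kappa_{0}\log|s|^{2}+O(\log\log|s|^{-1})$, where
$$
\kappa_{0}=-\sum_{x\in{\rm Sing}\,X_{0}}\left(\frac{\mu_{x}}{(n+2)!}-\widetilde{p}_{g,x}\right).
$$
Here $\mu_{x}$ is the Milnor number and $\widetilde{p}_{g,x}$ is the spectral genus. The two terms are the
logarithmic singularities of the Quillen metric and of the $L^{2}$-metric \cite[Ths.\,3.4, 7.14]{Y26}.
Integration over $C$ therefore gives
\begin{equation}
\label{eqn:two:degrees}
\deg V_{m}
=\int_{C^{o}}c_{1}(\lambda_{m},h_{L^{2}})+\sum_{x\in\Sigma_{\pi}}\widetilde{p}_{g,x}
=\int_{C^{o}}c_{1}(\lambda_{m},h_{Q})+\sum_{x\in\Sigma_{\pi}}\frac{\mu_{x}}{(n+2)!}.
\end{equation}
The first integrand is semi-positive \cite{Be09, MT08}. Eriksson and Freixas i Montplet \cite{EF26a} conjectured
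that $\kappa_{0}<0$, and this is now available from \cite[Th.\,B]{EF26a} for $n=1$ and from
\cite[Cor.\,3]{LYZ26} for $n\geq2$. Thus the second integral is the smaller one, and the positivity of direct
images does not determine its sign. Its integrand is the fiber integral of a Todd form times a Chern character
form \cite{BGS88}. We prove that this integral is non-negative for $m\geq n+1$. We then use the same method to obtain
Chern number inequalities for all projective manifolds.

From now on, no assumption is made on the singular fibers. Set
$$
w_{m}={\rm vol}\,\{u\in[0,1]^{n+1};\ m-1\leq u_{0}+\cdots+u_{n}\leq m\}.
$$
The integers $(n+1)!\,w_{m}$ $(1\leq m\leq n+1)$ are the Eulerian numbers. We have $\sum_{m}w_{m}=1$,
$w_{m}=w_{n+2-m}$ and $w_{1}=1/(n+1)!$. For an irreducible component $Z$ of $\Sigma_{\pi}$, let $\mu_{Z}$ be
the Samuel multiplicity of the Jacobian ideal of $\pi$ at the generic point of $Z$, and set
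$\deg_{H}Z=H^{\dim Z}\cdot Z$. When $Z$ is a point, $\mu_{Z}$ is its Milnor number.
The result for fibrations is the following (Section~\ref{sect:3}).

\begin{theorem}
\label{Mthm:fibration}
If $H$ is $\pi$-immersive, then
\begin{equation}
\label{eqn:main:1}
\sum_{m=1}^{n+1}w_{m}\deg V_{m}\ \geq\
\frac{1}{(n+2)!}\int_{X}\frac{c(\Omega^{1}_{X})}{(1+\pi^{*}K_{C})(1-H)^{n+2}}.
\end{equation}
Equality holds if $X$ is a hypersurface of $\bP^{n+1}\times C$ and $H=\cO(1)$. Moreover,
\begin{equation}
\label{eqn:main:2}
(n+2)!\,\deg V_{m}\ \geq\ H^{n+1}+\sum_{Z}\mu_{Z}\deg_{H}Z\qquad(m\geq n+1),
\end{equation}
and the constant $(n+2)!$ cannot be lowered.
\end{theorem}

Inserting \eqref{eqn:main:2} into \eqref{eqn:two:degrees}, we obtain the following.

\begin{corollary}
\label{Mcor:Quillen}
In the situation of \eqref{eqn:two:degrees}, for $m\geq n+1$,
$$
\int_{C^{o}}c_{1}(\lambda_{m},h_{Q})
=\int_{C^{o}}c_{1}(\lambda_{m},h_{L^{2}})+\sum_{s\in\pi(\Sigma_{\pi})}\kappa_{s}
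\ \geq\ \frac{H^{n+1}}{(n+2)!}\ \geq\ 0.
$$
\end{corollary}

For families of stable curves, the number of nodes is bounded by the degree of the Hodge bundle through Noether's
formula, and sharply by the inequality of Cornalba-Harris and Xiao \cite{CH88, Xi87}.
Theorem~\ref{Mthm:fibration} is a bound of this kind in arbitrary dimension and codimension.
For exact formulas in the case of pencils of hypersurfaces, see \cite{Mo22}.

Next, let $X$ be a connected projective manifold of dimension $n\geq1$, and let $H$ be immersive, that is,
$\pi$-immersive for the map to a point. Let $D$ be the sum of $n+2$ general members of $|H|$.
For $0\leq i\leq n$ and $1\leq m\leq n+1$, set
$$
h^{i}_{m}=\dim H^{i}\big(X,\Omega^{n-i}_{X}(\log D)((m-n-2)H)\big),
\qquad
\Gamma=\int_{X}c_{n}(\Omega^{1}_{X}(\log D)).
$$
Then $h^{0}_{m}=h^{0}(K_{X}+mH)$ and $\Gamma=(-1)^{n}\chi_{\rm top}(X\setminus D)=\sum_{i}h^{i}_{m}$.
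Here there is an inequality at every Hodge level (Section~\ref{sect:4}).

\begin{theorem}
\label{Mthm:convex}
For every convex function $f$ on $\{0,\ldots,n\}$,
\begin{equation}
\label{eqn:main:3}
\sum_{m=1}^{n+1}w_{m}\sum_{i=0}^{n}h^{i}_{m}f(i)\ \geq\ \Gamma\sum_{i=0}^{n}w_{i+1}f(i).
\end{equation}
Equality holds for hypersurfaces of $\bP^{n+1}$ with $H=\cO(1)$. In particular,
\begin{equation}
\label{eqn:main:4}
\Gamma\ \leq\ (n+1)!\sum_{m=1}^{n+1}w_{m}h^{0}(K_{X}+mH)\ \leq\ (n+1)!\,h^{0}(K_{X}+(n+1)H).
\end{equation}
\end{theorem}

As a consequence, one adjoint linear system controls the numerical invariants of $X$ (Section~\ref{sect:5}).
Set $\beta_{n}=(n(3n-1)/2)^{n}$ and $L=K_{X}+(n+2)H$.

\begin{theorem}
\label{Mthm:geography}
There are constants $C_{n}$, $t_{n}$ depending only on $n$ such that the following hold for every $(X,H)$ as above.
\par{\rm (1)} $L^{n}\leq\beta_{n}\Gamma\leq\beta_{n}(n+1)!\,h^{0}(K_{X}+(n+1)H)$.
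\par{\rm (2)} Every Chern number and every Betti number of $X$ has absolute value at most
$C_{n}\,h^{0}(K_{X}+(n+1)H)$.
\par{\rm (3)} If $K_{X}-t_{n}H$ is nef, then $\chi(K_{X})\geq K_{X}^{n}/(2\beta_{n}(n+1)!)>0$.
\end{theorem}

For comparison, the bounds in terms of the degree $H^{n}$ have order $(H^{n})^{n+1}$; see e.g.\ \cite{LV04}.
For manifolds immersed in an abelian variety, the twist by $H$ can be removed (Section~\ref{sect:6}).

\begin{theorem}
\label{Mthm:abelian}
Let $X$ be a connected projective $n$-fold with globally generated cotangent bundle, for instance a smooth
subvariety of an abelian variety. Set $e=(-1)^{n}\chi_{\rm top}(X)$.
\par{\rm (1)} For every convex $f$, one has
$\sum_{i}|\chi(\Omega^{n-i}_{X})|f(i)\geq e\sum_{i}w_{i+1}f(i)$. In particular,
$$
e\ \leq\ (n+1)!\,\chi(K_{X}).
$$
Equality holds for smooth divisors of abelian varieties.
\par{\rm (2)} $K_{X}^{n}\leq\beta_{n}(n+1)!\,\chi(K_{X})$.
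\par{\rm (3)} For given $n$ and $\chi(K_{X})$, the manifolds of this kind with ample canonical bundle have finitely
many deformation types.
\end{theorem}

In this setting, $\chi(K_{X})\geq0$ is a theorem of Green and Lazarsfeld \cite{GL87}, and the Severi inequality
$K_{X}^{n}\geq2\,n!\,\chi(K_{X})$ of \cite{Pa05, Ba15, Zh14} goes in the direction opposite to (2).
The Eulerian values for divisors appear in \cite{LS20}.
For $n\leq3$, the inequality $e\leq(n+1)!\chi(K_{X})$ follows from the positivity of Schur polynomials \cite{FL83},
and (2) holds with better constants by Miyaoka's inequality \cite{Mi87}. For $n=4$, however,
$$
720\,\chi(K_{X})=-c_{1}^{4}+4c_{1}^{2}c_{2}+3c_{2}^{2}+c_{1}c_{3}-c_{4},
$$
and this polynomial is negative on the sum of a very ample line bundle and a trivial bundle.
So our inequalities are not formal consequences of the positivity of a vector bundle, which is the source of the
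Chern number inequalities in \cite{DPS94, FL83}.

The method is as follows. A general linear projection maps $X$ onto a singular hypersurface of a manifold $P$.
After reduction modulo $p$, we form the direct image $\cM$ of $K_{X}$ as a module over the differential operators
of $P$. It is filtered both by the order and by the powers of the $p$-curvature, and these two filtrations are
transversal (Proposition~\ref{prop:two:filt}). The first computes the right-hand sides of \eqref{eqn:main:1} and
\eqref{eqn:main:3}. The second computes the left-hand sides. We then let $p\to\infty$.

Several ingredients have predecessors. The comparison between operators of order less than $p$ and poles of order
at most $p$, by means of the Cartier isomorphism, is used by Liu, Yau and Zhang \cite{LYZ26} for the local Durfee
inequality, and Eulerian weights occur there too. A related count is due to Du; see \cite[Sect.\,1.2]{LYZ26}.
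The filtration by the $p$-curvature is familiar from \cite{OV07}. The convex order was brought to this subject in
\cite{EF26b}, for the spectrum of a singularity and with the opposite sign.
Lemma~\ref{lemma:LW} is a twisted form of an identity of Libgober and Wood \cite{LW90}.
What we add is the use of general projections, for which both filtrations have torsion-free quotients,
the transversality at all levels, and the passage from it to global inequalities.

Section~\ref{sect:1} treats general projections and Section~\ref{sect:2} the two filtrations.
Theorems~\ref{Mthm:fibration}, \ref{Mthm:convex}, \ref{Mthm:geography} and \ref{Mthm:abelian} are proved in
Sections~\ref{sect:3}, \ref{sect:4}, \ref{sect:5} and \ref{sect:6}, respectively.

\medskip
\par{\bf Notation }
A line bundle, its first Chern class and their pullbacks are often denoted by one letter.
Projective bundles parametrize quotients of rank one. We write $t_{+}=\max(t,0)$ and $\bP=\bP^{n+1}$.

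\section{General projections and their normal sheaves}
\label{sect:1}

\subsection{Admissible morphisms}
Let $\phi\colon X\to P$ be a finite morphism of smooth connected projective varieties over an algebraically closed
field, with $\dim X=d$ and $\dim P=d+1$. Set $Z_{r}=\{x\in X;\ \dim\ker d\phi_{x}\geq r\}$.
We call $\phi$ {\em admissible} if, for each $r\geq1$, $Z_{r}$ is empty or has codimension at least $r+1$. Define
$$
\cN={\rm coker}(d\phi\colon T_{X}\to\phi^{*}T_{P}),\qquad\cN_{l}=\Sym^{l}\cN.
$$
Let $\nu\colon\widehat{X}={\rm Proj}\bigoplus_{l}\cN_{l}\to X$ be the projection and set
$\zeta=c_{1}(\cO_{\widehat{X}}(1))$.

\begin{lemma}
\label{lemma:Koszul}
Let $\phi$ be admissible.
\par{\rm (1)} The sheaves $\cN_{l}$ are torsion-free, $\widehat{X}$ is integral, and $\nu$ is an isomorphism over
$X\setminus Z_{1}$.
\par{\rm (2)} Let $\cE_{1}\to\cE_{0}\to\cN\to0$ be a presentation by vector bundles of ranks $d$ and $d+1$.
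Then the Koszul complex with terms $\Lambda^{i}\cE_{1}\otimes\Sym^{l-i}\cE_{0}$ is a resolution of $\cN_{l}$.
\par{\rm (3)} $\sum_{j}\nu_{*}(\zeta^{j})=c(\Omega^{1}_{X})/\phi^{*}c(\Omega^{1}_{P})$.
\end{lemma}

\begin{proof}
The scheme $Y={\rm Spec}\bigoplus_{l}\cN_{l}$ is locally defined by $d$ equations in the total space of
$\cE_{0}^{\lor}$, which is smooth of dimension $2d+1$. So each component of $Y$ has dimension at least $d+1$.
The fibers of $Y$ over $Z_{r}\setminus Z_{r+1}$ have dimension $r+1$. By admissibility, the part of $Y$ over $Z_{1}$
has dimension at most $d$. Over $X\setminus Z_{1}$, $Y$ is a line bundle.
Hence $Y$ is an irreducible, generically reduced local complete intersection of dimension $d+1$, and is therefore
integral. This gives (1), and (2) holds because the equations form a regular sequence.

It follows that $\widehat{X}\subset\bP(\phi^{*}T_{P})$ is the zero scheme of a regular section of
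$\Omega^{1}_{X}\otimes\cO(1)$. Its class is $\sum_{i}c_{i}(\Omega^{1}_{X})\zeta^{d-i}$.
The push-forward of $\sum_{j\geq0}\zeta^{j}$ from $\bP(\phi^{*}T_{P})$ is $\phi^{*}c(\Omega^{1}_{P})^{-1}$,
and (3) follows.
\end{proof}

Since $R\nu_{*}\cO(l)=\cN_{l}$ for $l\gg0$, every line bundle $\cG$ on $X$ satisfies
\begin{equation}
\label{eqn:ARR}
\chi(X,\cG\otimes\cN_{l})=(\zeta^{d})\,l^{d}/d!+O(l^{d-1})\qquad(l\to\infty).
\end{equation}

\subsection{Set up}
\label{sect:1.2}
We treat the two situations of the Introduction together. Let $B$ be a point or a compact Riemann surface.
Let $\pi\colon X\to B$ be surjective with $d=\dim X=n+\dim B$, and let $H$ be $\pi$-immersive.
If $B$ is a point, then $\Sigma_{\pi}=\emptyset$. Set $P=\bP\times B$, with projection $q\colon P\to B$, and
$$
\Gamma=\int_{X}\frac{c(\Omega^{1}_{X})}{\pi^{*}c(\Omega^{1}_{B})\,(1-H)^{n+2}}.
$$
When $B$ is a point, this is the number $\Gamma$ of the Introduction, by the residue sequence.

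\begin{lemma}
\label{lemma:generic}
General sections $s_{0},\ldots,s_{n+1}\in H^{0}(X,H)$ define an admissible morphism
$\phi=([s_{0}:\cdots:s_{n+1}],\pi)\colon X\to P$. It is an immersion at the generic point of each component of
$\Sigma_{\pi}$.
\end{lemma}

\begin{proof}
Since $d\leq n+1$, the sections have no common zero. Since $H$ is $\pi$-ample, $\phi$ is finite.
Set $N_{x}=\ker d\pi_{x}$. Its dimension is $n$ for $x\notin\Sigma_{\pi}$ and $n+1$ for $x\in\Sigma_{\pi}$.
Trivialize $H$ near $x$. By hypothesis, the map $H^{0}(X,H)\to\bC\oplus N_{x}^{\lor}$,
$s\mapsto(s(x),ds|_{N_{x}})$, is surjective. The $s_{i}$ thus give a matrix of size $(1+\dim N_{x})\times(n+2)$,
whose corank is $\dim\ker d\phi_{x}$. The condition that the corank be at least $r$ has codimension
$r(r+1)$ in $H^{0}(X,H)^{n+2}$ if $x\notin\Sigma_{\pi}$, and codimension $r^{2}$ if $x\in\Sigma_{\pi}$.
Count dimensions on the incidence variety. For general sections, $Z_{r}\setminus\Sigma_{\pi}$ has codimension at
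least $r(r+1)$ in $X$, and $Z_{r}$ meets each component of $\Sigma_{\pi}$ in codimension at least $r^{2}$.
As $\Sigma_{\pi}\neq X$, both assertions follow.
\end{proof}

By Lemma~\ref{lemma:Koszul} (3), $\zeta^{d}=\Gamma$ for every admissible $\phi$ of this form.

\begin{lemma}
\label{lemma:Gamma}
For $\phi$ as in Lemma~\ref{lemma:generic}, the class $\zeta$ is nef and
$\Gamma\geq H^{d}+\sum_{Z}\mu_{Z}\deg_{H}Z$.
\end{lemma}

\begin{proof}
The bundle $T_{\bP}(-1)$ is globally generated, and its sections induce sections of $\zeta-H$ on $\widehat{X}$.
Their base scheme is $\widehat{\Sigma}={\rm Proj}\,\Sym(\cN/{\rm im}\,T_{\bP})$.
Now $\cN/{\rm im}\,T_{\bP}={\rm coker}(d\pi)$ is the restriction of $\pi^{*}T_{B}$ to the critical scheme of $\pi$.
So $\nu$ maps $\widehat{\Sigma}$ isomorphically onto that scheme, and
$\zeta|_{\widehat{\Sigma}}=\pi^{*}T_{B}$. This class is numerically trivial on $\widehat{\Sigma}$, because
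$\pi(\Sigma_{\pi})$ is finite. On a curve not contained in $\widehat{\Sigma}$, both $\zeta-H$ and $H$ have
non-negative degree. Hence $\zeta$ is nef.

Blow up $\widehat{\Sigma}$ and let $E$ be the exceptional Cartier divisor. Then $M=\zeta-H-E$ is globally generated.
Let $E_{Z}$ be the part of the cycle $E$ that dominates $Z$, and set $z=\dim Z$.
Since $\zeta$, $M$, $H$ are nef and $E$ is effective,
$$
\zeta^{d}\geq\zeta\,(M+H)^{d-1}=(M+H)^{d}+E\,(M+H)^{d-1}\geq H^{d}+\sum_{Z}E_{Z}\,M^{d-1-z}H^{z}.
$$
The map $\nu$ is an isomorphism over the generic point of $Z$, and $M+E$ comes from $\widehat{X}$.
By the description of the Samuel multiplicity as a Segre class \cite[Sect.\,4.3]{Fu98}, the push-forward of
$E_{Z}M^{d-1-z}$ to $X$ is $\mu_{Z}[Z]$.
\end{proof}

\section{Two filtrations in positive characteristic}
\label{sect:2}

In Sections~\ref{sect:2.1} and \ref{sect:2.2}, the ground field $\bk$ is algebraically closed of characteristic
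$p>0$, and $F$ is the absolute Frobenius. For a coherent sheaf $\cF$ on a smooth variety $Y$, let $F^{!}\cF$ be
${\mathcal H}om(F_{*}\cO_{Y},\cF)$, with $\cO_{Y}$ acting through the first argument. By duality for finite maps,
\begin{equation}
\label{eqn:shriek}
F^{!}(K_{Y}\otimes\cF)\cong K_{Y}\otimes F^{*}\cF.
\end{equation}

\subsection{Transversality}
\label{sect:2.1}
Let $\cD$ be the sheaf of crystalline differential operators on $P$, and $\cD_{l}$ its part of order at most $l$.
In \'etale coordinates, $\cD$ is free over $\cO_{P}$ on the monomials in $\partial_{0},\ldots,\partial_{d}$.
We use the following facts \cite[Sects.\,1, 2]{BMR08}. For a vector field $v$, let $v^{[p]}$ be its $p$-th power
as a derivation. Then $\psi(v)=v^{p}-v^{[p]}$ is central in $\cD$, $\psi$ is additive, $\psi(gv)=g^{p}\psi(v)$,
and $\psi(\partial_{b})=\partial_{b}^{p}$. If ${\mathcal I}$ is the ideal generated by the $\psi(v)$, then
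$\cD/{\mathcal I}={\mathcal E}nd_{\cO_{P}^{p}}(\cO_{P})$.

\begin{proposition}
\label{prop:two:filt}
Let $\phi\colon X\to P$ be admissible. There is an $\cO_{P}$-module $\cM$ with submodules
$0=\cM_{-1}\subset\cM_{0}\subset\cdots$ and $\cM=\cM^{0}\supset\cM^{1}\supset\cdots$ such that:
\par{\rm (1)} $\cM_{l}/\cM_{l-1}\cong\phi_{*}(K_{X}\otimes\cN_{l})$.
\par{\rm (2)} $\cM^{i}/\cM^{i+1}\cong F^{!}\phi_{*}(K_{X}\otimes\cN_{i})$.
\par{\rm (3)} For $j\geq1$, the map $\cM_{jp-1}\to\cM/\cM^{j}$ is injective. It is bijective if $Z_{1}=\emptyset$.
\par{\rm (4)} The $\psi(v)$, $v\in H^{0}(P,T_{P})$, act on $\cM$ as commuting $\cO_{P}$-linear maps, sending
$\cM_{l}$ to $\cM_{l+p}$ and $\cM^{i}$ to $\cM^{i+1}$. The map $\psi(v)$ induces multiplication by $v^{p}$ in
{\rm (1)}, and $F^{!}$ of multiplication by $v$ in {\rm (2)}.
\end{proposition}

\begin{proof}
We construct sheaves on $X$ which are quasi-coherent over $\cO_{X}^{p}$. The functor $\phi_{*}$ is exact on such
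sheaves, and we apply it at the end. We omit $\phi^{-1}$ from the notation.

{\em (Step 1) }
Left multiplication gives $\phi^{*}\cD=\cO_{X}\otimes_{\cO_{P}}\cD$ a flat connection $\nabla$. It commutes with
$\cO_{X}^{p}$ and with the right action of $\cD$. Let $\cM$ be its de Rham cohomology sheaf in the top degree $d$.
It is a right $\cD$-module, and in particular an $\cO_{P}$-module.

Consider the subcomplexes with terms $\Omega^{d-i}_{X}\otimes\phi^{*}\cD_{l-i}$ in degree $d-i$.
The $l$-th successive quotient is $K_{X}$ tensored with the Koszul complex
$\Lambda^{i}T_{X}\otimes\Sym^{l-i}\phi^{*}T_{P}$. By Lemma~\ref{lemma:Koszul} (2), its only cohomology is
$K_{X}\otimes\cN_{l}$, in degree $d$. Hence the top cohomology sheaves $\cM_{l}$ of the subcomplexes inject into
one another and satisfy (1).

{\em (Step 2) }
Take \'etale coordinates $x_{1},\ldots,x_{d}$ on $X$ and $y_{0},\ldots,y_{d}$ on $P$. Then
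$$
\cM=\cO_{X}[\partial_{0},\ldots,\partial_{d}]\Big/\sum_{a}{\rm im}\,\nabla_{a},
\qquad
\nabla_{a}=\frac{\partial}{\partial x_{a}}+\sum_{b}\frac{\partial y_{b}}{\partial x_{a}}\,\partial_{b}.
$$
For a derivation $\delta$ and an element $u$ of a commutative ring of characteristic $p$, Jacobson's formula gives
$(\delta+u)^{p}=\delta^{p}+\delta^{p-1}(u)+u^{p}$. Since $(\partial/\partial x_{a})^{p}=0$, the operator
$\nabla_{a}^{p}$ is multiplication by $\sum_{b}(\partial y_{b}/\partial x_{a})^{p}\partial_{b}^{p}$.
Its image lies in that of $\nabla_{a}$, so
\begin{equation}
\label{eqn:p:curv}
\sum_{b}\Big(\frac{\partial y_{b}}{\partial x_{a}}\Big)^{p}\psi(\partial_{b})=0\quad\text{on }\cM.
\end{equation}

{\em (Step 3) }
Set $\cM^{i}=\cM{\mathcal I}^{i}$. Regard an $\cO_{X}$-module $\cG$ as an $\cO_{X}^{p}$-module $\cG'$ through the
isomorphism $\cO_{X}\cong\cO_{X}^{p}$, and set $\cG^{\natural}={\mathcal H}om_{\cO_{P}^{p}}(\cO_{P},\cG')$.
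Locally this is a sum of copies of $\cG'$, and $\phi_{*}\cG^{\natural}=F^{!}\phi_{*}\cG$.

We have $\phi^{*}(\cD/{\mathcal I})={\mathcal H}om_{\cO_{P}^{p}}(\cO_{P},\cO_{X})$, on which $\nabla$ is composition
with the exterior derivative. The Cartier isomorphism $K_{X}/d\Omega_{X}^{d-1}\cong K_{X}'$
\cite[Th.\,7.2]{Ka70} gives $\cM/\cM^{1}=K_{X}^{\natural}$. Multiplication by products of $i$ elements $\psi(v)$
then defines a surjection $(K_{X}\otimes\Sym^{i}\phi^{*}T_{P})^{\natural}\to\cM^{i}/\cM^{i+1}$.
By \eqref{eqn:p:curv}, it factors through a surjection
\begin{equation}
\label{eqn:surj}
(K_{X}\otimes\cN_{i})^{\natural}\longrightarrow\cM^{i}/\cM^{i+1}.
\end{equation}

{\em (Step 4) }
Near a point of $X\setminus Z_{1}$, choose the coordinates with $x_{a}=y_{a}\circ\phi$ for $1\leq a\leq d$.
Then $\partial_{0}$ is a frame of $\cN$. By (1), $\cM=\cO_{X}[\partial_{0}]$, and $\cM_{l}$ consists of the
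polynomials of degree at most $l$. By \eqref{eqn:p:curv}, $\psi(\partial_{a})$ acts as
$-(\partial y_{0}/\partial x_{a})^{p}\partial_{0}^{p}$. Hence $\cM^{i}=\partial_{0}^{ip}\cO_{X}[\partial_{0}]$.
So \eqref{eqn:surj} and the map in (3) are bijective on $X\setminus Z_{1}$.

By Lemma~\ref{lemma:Koszul} (1) and Step 1, the sources of these two maps have no non-zero local section supported
on $Z_{1}$. Both maps are therefore injective on $X$. This proves (2) and (3).
Assertion (4) follows from the construction, the symbol of $\psi(v)$ being $v^{p}$.
\end{proof}

\subsection{The Eulerian weights}
\label{sect:2.2}
Let $P=\bP\times B$. For $a\geq1$, set
$$
N_{m}(a)=\#\{\gamma\in\{0,\ldots,p-1\}^{n+2};\ |\gamma|=mp-a\}.
$$
Eliminating the last entry of $\gamma$, we find that for fixed $a$ and $p\to\infty$,
\begin{equation}
\label{eqn:Nm}
\sum_{m}N_{m}(a)=p^{n+1},\qquad N_{m}(a)=w_{m}p^{n+1}+O(p^{n}).
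\end{equation}
For $p\geq a$, $N_{m}(a)$ vanishes unless $1\leq m\leq n+2$. Note that $N_{n+2}(1)=0$ and $w_{n+2}=0$.

\begin{lemma}
\label{lemma:push}
For a coherent sheaf $\cF$ on $P$, there are functorial isomorphisms
$$
R^{i}q_{*}\big((F^{!}\cF)(a)\big)\cong\bigoplus_{m}F^{!}\big(R^{i}q_{*}\cF(m)\big)^{\oplus N_{m}(a)}.
$$
\end{lemma}

\begin{proof}
Sort the monomials in the homogeneous coordinates by their exponents modulo $p$. This gives an isomorphism
$F_{*}\cO_{P}(-a)\cong\bigoplus_{m}(q^{*}F_{*}\cO_{B})(-m)^{\oplus N_{m}(a)}$, linear over $F_{*}\cO_{B}$.
Substitute it in $F_{*}((F^{!}\cF)(a))={\mathcal H}om(F_{*}\cO_{P}(-a),\cF)$ and apply $R^{i}q_{*}$.
The projection formula and $q\circ F=F\circ q$ give the assertion.
\end{proof}

\subsection{Reduction modulo $p$}
\label{sect:2.3}
The data of Section~\ref{sect:1.2} have a model over a finitely generated subring $A_{0}\subset\bC$.
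By a {\em reduction} we mean the geometric fiber of this model at a closed point of ${\rm Spec}\,A_{0}$.
After inverting a non-zero element of $A_{0}$, we may assume that the models of $X$ and $B$ are smooth with
connected geometric fibers and that every reduction of $\phi$ is admissible. In the same way, we may assume that
finitely many given direct images and cohomology groups commute with reduction, and that finitely many given ample
classes remain ample. There are always reductions of arbitrarily large characteristic.

\section{The degree of the direct image}
\label{sect:3}

In this section $B=C$, and $\phi$ is an admissible morphism as in Section~\ref{sect:1.2}.
We use the following semi-positivity theorem \cite{Fj78}, \cite[Th.\,III]{Vi83}: if a complex projective manifold
$X'$ maps onto $C$, then the direct image of $K_{X'/C}$ is nef.
Let $X'\to X$ be the double cover branched along a smooth member of $|2mH|$.
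Then $V_{m}$ is a direct summand of this direct image, so $V_{m}$ is nef.

\begin{proof}[Proof of Theorem~\ref{Mthm:fibration}]
{\em (Step 1) }
Fix a rational number $\epsilon>0$. For $1\leq m\leq n+2$ with $V_{m}\neq0$, the class
$\cO(1)+\epsilon\cdot({\rm fiber})$ on $\bP(V_{m})$ is ample. Choose the model so that these $V_{m}$ commute with
reduction and these classes remain ample.

In a reduction, let ${\mathcal Q}\neq0$ be a quotient bundle of $F^{*}V_{m}$. Pull the ample class back by the
finite map $\bP({\mathcal Q})\to\bP(V_{m})$. Its top self-intersection is
$\deg{\mathcal Q}+\epsilon p\rk{\mathcal Q}$, which is therefore positive. Torsion only increases the degree,
and a quotient of a direct sum is an iterated extension of quotients of the summands. Hence
\begin{equation}
\label{eqn:almost:nef}
\deg{\mathcal Q}\geq-\epsilon p\rk{\mathcal Q}
\end{equation}
for every coherent quotient ${\mathcal Q}$ of a direct sum of bundles $F^{*}V_{m}$, $1\leq m\leq n+2$.

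{\em (Step 2) }
By Serre's vanishing theorem on the model, there is $a\geq1$ such that the bundles $\Omega^{i}_{X}(tH)$ have no
higher direct images under $\pi$, for all $i$ and all $t\geq a$. These bundles are flat over $A_{0}$, so the same
holds in every reduction.

We have $K_{X}\otimes\Lambda^{i}T_{X}=\Omega_{X}^{d-i}$ and $T_{P}=T_{\bP}\oplus T_{C}$. For $t\geq1$, the Euler
sequence resolves $\Sym^{t}T_{\bP}$ by sums of $\cO(t-1)$ and $\cO(t)$.
By Lemma~\ref{lemma:Koszul} (2), the sheaves $K_{X/C}(aH)\otimes\cN_{l}$ thus have no higher direct images,
for all $l\geq0$ and in every reduction. Let $W_{l}$ be their direct images.

By the same Koszul resolution, $\chi(W_{l})$ and $\chi(W_{l}\otimes\cO_{C}({\rm point}))$ are the same in all
reductions as over $\bC$. By \eqref{eqn:ARR}, both are $\Gamma l^{n+1}/(n+1)!+O(l^{n}+1)$.
Their difference is $\rk W_{l}$. Riemann-Roch on $C$ now gives
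\begin{equation}
\label{eqn:deg:W}
\deg W_{l}=\Gamma\,l^{n+1}/(n+1)!+O(l^{n}+1),
\end{equation}
with a constant independent of the reduction.

{\em (Step 3) }
In a reduction of characteristic $p\geq a$, set
$$
{\mathcal A}=q_{*}\big(\cM_{p-1}(a)\big)\otimes K_{C}^{-1},
\qquad
{\mathcal B}=q_{*}\big((\cM/\cM^{1})(a)\big)\otimes K_{C}^{-1}.
$$
By Proposition~\ref{prop:two:filt} (1) and Step 2, ${\mathcal A}$ is an iterated extension of
$W_{0},\ldots,W_{p-1}$. By Proposition~\ref{prop:two:filt} (2), Lemma~\ref{lemma:push} and \eqref{eqn:shriek},
${\mathcal B}=\bigoplus_{m}(F^{*}V_{m})^{\oplus N_{m}(a)}$. From \eqref{eqn:deg:W} and \eqref{eqn:Nm} we get
$$
\deg{\mathcal A}=\frac{\Gamma\,p^{n+2}}{(n+2)!}+O(p^{n+1}),
\qquad
\deg{\mathcal B}=p^{n+2}\sum_{m=1}^{n+1}w_{m}\deg V_{m}+O(p^{n+1}).
$$
By Proposition~\ref{prop:two:filt} (3), ${\mathcal A}$ is a subsheaf of ${\mathcal B}$.
Applying \eqref{eqn:almost:nef} to ${\mathcal B}/{\mathcal A}$, we obtain
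$$
\deg{\mathcal B}-\deg{\mathcal A}\geq-\epsilon\,p^{n+2}\max_{m\leq n+2}\rk V_{m}.
$$
Divide by $p^{n+2}$, let $p\to\infty$, and then let $\epsilon\to0$. This proves \eqref{eqn:main:1}.
If $X$ is a hypersurface of $P$, take for $\phi$ the inclusion. Then ${\mathcal A}={\mathcal B}$, and equality holds.

{\em (Step 4) }
A non-zero section of $H$ embeds $V_{m}$ in $V_{m+1}$. As $V_{m+1}$ is nef, the cokernel has non-negative degree.
So $\deg V_{m}$ is non-decreasing in $m$, and \eqref{eqn:main:2} follows from \eqref{eqn:main:1} and
Lemma~\ref{lemma:Gamma}. The next example shows that the constant is optimal.
\end{proof}

\begin{example}
Let $X\subset\bP\times\bP^{1}$ be a general pencil of hypersurfaces of degree $k$.
It has $(n+2)(k-1)^{n+1}$ non-degenerate critical points, and the adjunction sequence gives
$\deg V_{m}=\binom{k+m-1}{n+1}$. For fixed $m$, the ratio of these numbers tends to $(n+2)!$ as $k\to\infty$.
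\end{example}

\section{Twisted Hodge numbers and Eulerian numbers}
\label{sect:4}

In this section and the next, $B$ is a point.

\subsection{Free modules of sections}
By Bertini's theorem, we may suppose that the divisors $D_{i}=\{s_{i}=0\}$ are smooth and that $D=\sum_{i}D_{i}$ has
normal crossings. Set $\cE=\Omega^{1}_{X}(\log D)$. Let $\Xi$ be the Lie algebra of the diagonal torus of $\bP$,
with basis $\xi_{0},\ldots,\xi_{n}$, and set $R=\Sym\Xi$. The map $d\phi$ induces a morphism between the exact
sequences
$$
\begin{aligned}
&0\to\cE^{\lor}\to T_{X}\to\textstyle\bigoplus_{i}\cO_{D_{i}}(D_{i})\to0,\\
&0\to\Xi\otimes\cO_{X}\to\phi^{*}T_{\bP}\to\textstyle\bigoplus_{i}\cO_{D_{i}}(D_{i})\to0,
\end{aligned}
$$
which is the identity on the last terms. We obtain a presentation
\begin{equation}
\label{eqn:log:pres}
\cE^{\lor}\longrightarrow\Xi\otimes\cO_{X}\longrightarrow\cN\longrightarrow0.
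\end{equation}
Consider the graded $R$-modules $Q_{m}=\bigoplus_{l\geq0}H^{0}(X,K_{X}(mH)\otimes\cN_{l})$.

\begin{lemma}
\label{lemma:free}
Let $1\leq m\leq n+1$. Over $\bC$, and in all reductions of a suitable model, the sheaves
$K_{X}(mH)\otimes\cN_{l}$ have no higher cohomology and $Q_{m}\cong\bigoplus_{i}R(-i)^{\oplus h^{i}_{m}}$. Moreover,
$$
h^{i}_{m}=(-1)^{i}\chi\big(\Lambda^{n-i}\cE((m-n-2)H)\big)=h^{n-i}_{n+2-m},
\qquad
\sum_{i}h^{i}_{m}=\Gamma.
$$
\end{lemma}

\begin{proof}
For $t\geq1$ and $r+j<n$, we have $H^{j}(X,\Lambda^{r}\cE(-tH))=0$. This is the Akizuki-Nakano theorem on the
strata of $D$, applied to the graded pieces of the weight filtration.
The Serre dual of $\Lambda^{n-i}\cE((m-n-2)H)$ is $\Lambda^{i}\cE(-mH)$. Hence the former bundle has cohomology only
in degree $i$, and the first two equalities hold. Only finitely many groups are involved, so we may assume
that they have the same dimensions in all reductions.

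By Lemma~\ref{lemma:Koszul} (2) and \eqref{eqn:log:pres}, $\bigoplus_{l}K_{X}(mH)\otimes\cN_{l}$ has a resolution
whose term in degree $-i$ is
$$
K_{X}(mH)\otimes\Lambda^{i}\cE^{\lor}\otimes R(-i)=\Lambda^{n-i}\cE((m-n-2)H)\otimes R(-i).
$$
Its hypercohomology spectral sequence is concentrated in total degree $0$. So the higher cohomology vanishes, and
$Q_{m}$ is an iterated extension of the free modules $R(-i)^{\oplus h^{i}_{m}}$.
Comparing the growth of $Q_{m}$ with \eqref{eqn:ARR} gives $\sum_{i}h^{i}_{m}=\Gamma$.
\end{proof}

\subsection{Counting generators}
Let $S=\bk[\eta_{0},\ldots,\eta_{n}]$ with $\deg\eta_{i}=1$. We consider graded $S$-modules that vanish in degrees
$\leq0$ and have finite-dimensional graded pieces. If such a module $U$ is free, let $g_{j}(U)$ be the number of
elements of degree at most $j$ in a homogeneous basis.

\begin{lemma}
\label{lemma:count}
{\rm (1)} Let $U'$ be free on generators of degrees $d_{1},\ldots,d_{r}$. Suppose there is an exact sequence
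$0\to U(-1)\to U\to U'\to0$ or $0\to U'\to U\to U(-1)\to0$.
Then $U$ is free and $g_{j}(U)=\sum_{t}(j+1-d_{t})_{+}$.
\par{\rm (2)} If $U\to\widetilde{U}$ is an injective graded map of free modules, then
$g_{j}(U)\leq g_{j}(\widetilde{U})$.
\end{lemma}

\begin{proof}
(1) The module $T={\rm Tor}^{S}_{1}(U,\bk)$ is a quotient of $T(-1)$ in the first case and a submodule of $T(-1)$
in the second. By induction on the degree, $T=0$. So $U$ is free, the sequence splits, and
$\dim(U\otimes\bk)_{l}=\dim(U\otimes\bk)_{l-1}+\dim(U'\otimes\bk)_{l}$. Summing twice gives the formula.

(2) The submodule of $U$ generated in degrees $\leq j$ is free of rank $g_{j}(U)$. It injects into the corresponding
submodule of $\widetilde{U}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Mthm:convex}]
{\em (Step 1) }
In a reduction as in Lemma~\ref{lemma:free}, set
$$
U=\bigoplus_{l\geq1}H^{0}\big(\bP,\cM_{lp-1}(1)\big),
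\qquad
\widetilde{U}=\bigoplus_{l\geq1}H^{0}\big(\bP,(\cM/\cM^{l})(1)\big).
$$
Let $\eta_{i}$ act by $\psi(\xi_{i})$. By Proposition~\ref{prop:two:filt} (3), (4), these are graded $S$-modules and
$U\to\widetilde{U}$ is an injective graded map. By Lemmas~\ref{lemma:free} and \ref{lemma:push}, the successive
quotients of both filtrations of $\cM(1)$ have no higher cohomology.

{\em (Step 2) }
The inclusions $\cM_{(l-1)p-1}\subset\cM_{lp-1}$ give an exact sequence $0\to U(-1)\to U\to U'\to0$.
The sheaves $\cM_{(l-1)p+r}$ $(0\leq r<p)$ induce a finite filtration of $U'$. Its quotients are the modules
$\bigoplus_{l\geq1}(Q_{1})_{(l-1)p+r}$, on which $\eta_{i}$ acts as $\xi_{i}^{p}$.
By Lemma~\ref{lemma:free}, they are free. Their generators, taken together, are the elements $\xi^{\gamma}c$,
where $\gamma\in\{0,\ldots,p-1\}^{n+1}$ and $c$ runs through a homogeneous $R$-basis of $Q_{1}$.
If $\deg c=i$, this generator has degree $1+\lfloor(i+|\gamma|)/p\rfloor$ in $U'$.
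Thus $U'$ is free. By Lemma~\ref{lemma:count} (1), $U$ is free and
$$
g_{j}(U)=\sum_{i}h^{i}_{1}\sum_{\gamma}\Big(j-\Big\lfloor\frac{i+|\gamma|}{p}\Big\rfloor\Big)_{+}
=p^{n+1}\,\Gamma\sum_{t=0}^{n}w_{t+1}(j-t)_{+}+O(p^{n}).
$$

{\em (Step 3) }
The projections $\cM/\cM^{l}\to\cM/\cM^{l-1}$ give an exact sequence
$0\to\widetilde{U}'\to\widetilde{U}\to\widetilde{U}(-1)\to0$.
By Proposition~\ref{prop:two:filt} (2), (4) and Lemma~\ref{lemma:push}, the module $\widetilde{U}'$ is
$\bigoplus_{m}Q_{m}(-1)^{\oplus N_{m}(1)}$, with $\eta_{i}$ acting as $\xi_{i}$ and with scalars twisted by the
Frobenius automorphism of $\bk$. By Lemmas~\ref{lemma:free} and \ref{lemma:count} (1), $\widetilde{U}$ is free and
$$
g_{j}(\widetilde{U})=\sum_{m=1}^{n+1}N_{m}(1)\sum_{i}h^{i}_{m}(j-i)_{+}.
$$

{\em (Step 4) }
Apply Lemma~\ref{lemma:count} (2), divide by $p^{n+1}$ and let $p\to\infty$. By \eqref{eqn:Nm}, we obtain
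\eqref{eqn:main:3} for $f(i)=(j-i)_{+}$. For affine $f$, both sides of \eqref{eqn:main:3} equal $\Gamma f(n/2)$,
by Lemma~\ref{lemma:free} and the symmetry of the $w_{m}$. Every convex function on $\{0,\ldots,n\}$ is an affine
function plus a non-negative combination of the functions $(j-i)_{+}$. This proves \eqref{eqn:main:3}.
For a hypersurface, take for $\phi$ the inclusion in general coordinates. Then $U=\widetilde{U}$, and equality holds.
The case $j=1$ gives \eqref{eqn:main:4}, since $h^{0}(K_{X}+mH)$ is non-decreasing in $m$.
\end{proof}

\section{Chern numbers and Betti numbers}
\label{sect:5}

Write $c_{j}=c_{j}(\cE)$, with $c_{-1}=0$. Then $c_{1}=L$, and $c_{j}=\nu_{*}(\zeta^{j})$ by
Lemma~\ref{lemma:Koszul} (3).

\begin{lemma}
\label{lemma:LW}
For $1\leq m\leq n+1$ and $b=m-\frac{n+2}{2}$,
$$
\sum_{i}\Big(i-\frac{n}{2}\Big)^{2}h^{i}_{m}
=\frac{n}{12}\,c_{n}+\frac{1}{6}\,c_{1}c_{n-1}+\Big(b^{2}-\frac{n+2}{12}\Big)c_{n-2}H^{2}.
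$$
\end{lemma}

\begin{proof}
Let $x_{1},\ldots,x_{n}$ be the Chern roots of $\cE$. Since
${\rm Td}(T_{X})={\rm Td}(\cE^{\lor})\,{\rm Td}(H)^{n+2}$, Lemma~\ref{lemma:free} and Riemann-Roch give
$$
\sum_{i}h^{i}_{m}e^{(i-\frac{n}{2})t}
=\int_{X}e^{bH}\Big(\frac{H/2}{\sinh(H/2)}\Big)^{n+2}\prod_{j}\frac{x_{j}\sinh((x_{j}-t)/2)}{\sinh(x_{j}/2)}.
$$
Up to terms of total degree at least $5$, the $j$-th factor of the product is
$$
(x_{j}-t)+\Big(\frac{x_{j}t^{2}}{8}-\frac{x_{j}^{2}t}{12}-\frac{t^{3}}{24}\Big).
$$
The coefficient of $t^{2}$ in the integral comes from the terms of total degree $n+2$. It equals
$$
\Big(\frac{b^{2}}{2}-\frac{n+2}{24}\Big)c_{n-2}H^{2}+\frac{n}{8}\,c_{n}+\frac{1}{12}(c_{1}c_{n-1}-nc_{n}).
$$
Multiplying by $2$, we get the formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Mthm:geography}]
Let $J$ be the bundle of $1$-jets of $H$, an extension of $H$ by $\Omega^{1}_{X}(H)$. It is globally generated,
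since $H$ is immersive. Hence $c_{1}(J)=L-H$ and $L$ are nef.

(1) Take $m=n+1$ in Lemma~\ref{lemma:LW}. Then $b^{2}=n^{2}/4\geq(n+2)/12$, and $c_{n-2}H^{2}\geq0$ because
$\zeta$ is nef. The left-hand side is at most $n^{2}\Gamma/4$. Therefore
$$
L\,\zeta^{n-1}=c_{1}c_{n-1}\leq\frac{n(3n-1)}{2}\,\Gamma.
$$
The Khovanskii-Teissier inequality for nef classes on $\widehat{X}$ \cite[Th.\,1.6.1]{La04} says that
$(L^{n})(\zeta^{n})^{n-1}\leq(L\,\zeta^{n-1})^{n}$. Since $\zeta^{n}=\Gamma\geq H^{n}>0$, we get
$L^{n}\leq\beta_{n}\Gamma$. The second inequality is \eqref{eqn:main:4}.

(2) For a monomial $c_{I}(J)$ of degree $n-j$ in the Chern classes of the nef bundle $J$, we have
$0\leq c_{I}(J)H^{j}\leq c_{1}(J)^{n-j}H^{j}$ by \cite[Cor.\,2.6]{DPS94}. Since $H$ and $L-H$ are nef,
\begin{equation}
\label{eqn:DPS}
0\leq c_{I}(J)H^{j}\leq L^{n},\qquad\text{and}\qquad c_{I}(J)H^{j}\leq L^{n-1}H\quad\text{if }j\geq1.
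\end{equation}
Let $X_{i}$ be a smooth complete intersection of $n-i$ members of $|H|$. The Chern numbers of $X$ and the Euler
numbers of the $X_{i}$ are universal linear combinations of the numbers in \eqref{eqn:DPS}.
By the Lefschetz hyperplane theorem and Poincar\'e duality, for $i\leq n$,
$$
b_{2n-i}(X)=b_{i}(X)\leq b_{i}(X_{i})\leq|\chi_{\rm top}(X_{i})|+2\sum_{l<i}b_{l}(X).
$$
By induction on $i$, all Chern and Betti numbers are $O(L^{n})$, with constants depending only on $n$. Now apply (1).

(3) By Kodaira vanishing and Riemann-Roch, $h^{0}(K_{X}+(n+1)H)-\chi(K_{X})$ is a universal linear combination of
the numbers $c_{I}(J)H^{j}$ with $j\geq1$. By (1) and \eqref{eqn:DPS}, there is $C'_{n}>0$ depending only on $n$ with
$$
\chi(K_{X})\geq\frac{L^{n}}{\beta_{n}(n+1)!}-C'_{n}\,L^{n-1}H.
$$
If $K_{X}-tH$ is nef with $t>0$, then $L^{n-1}H\leq L^{n}/t$ and $L^{n}\geq K_{X}^{n}>0$.
Take $t_{n}=2\beta_{n}(n+1)!\,C'_{n}$.
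\end{proof}

\section{Manifolds immersed in abelian varieties}
\label{sect:6}

\subsection{Removing the twist}
\label{sect:6.1}
We use coverings induced by isogenies, as in \cite{Pa05}. Let $\pi\colon X\to B$ be as in Section~\ref{sect:1.2}.
Let $\alpha\colon X\to A$ be a map to an abelian variety such that $(\alpha,\pi)$ is an immersion.
Fix a very ample bundle $\Theta$ on $A$. For $r\geq1$, let $X^{(r)}$ be a component of the fiber product of
$\alpha$ and the multiplication $[r]\colon A\to A$. Let $u_{r}\colon X^{(r)}\to X$ and
$\alpha_{r}\colon X^{(r)}\to A$ be the projections, and set $H_{r}=\alpha_{r}^{*}\Theta$.
Then $u_{r}$ is \'etale, $H_{r}$ is $(\pi\circ u_{r})$-immersive, and in rational cohomology
$$
H_{r}=r^{-2}u_{r}^{*}\alpha^{*}\Theta.
$$
Consider a linear inequality between integrals of polynomials in $c(T_{X})$, $\pi^{*}K_{B}$ and $H$ which holds for
all $(X^{(r)},H_{r})$. Divide it by $\deg u_{r}$ and let $r\to\infty$. We find that it holds on $X$ with $H$
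replaced by $0$.

\begin{proof}[Proof of Theorem~\ref{Mthm:abelian}]
The Albanese map of $X$ is an immersion, so Section~\ref{sect:6.1} applies. By Lemma~\ref{lemma:free} and
Riemann-Roch, $h^{i}_{m}$ is a characteristic number, whose value at $H=0$ is $(-1)^{i}\chi(\Omega_{X}^{n-i})$.
This value is non-negative, being a limit of non-negative numbers. The values of $\Gamma$ and $L^{n}$ at $H=0$ are
$e$ and $K_{X}^{n}$. So the inequalities in (1) follow from Theorem~\ref{Mthm:convex}, and (2) follows from
Theorem~\ref{Mthm:geography} (1).

For a smooth divisor $X$ of an abelian variety, with normal bundle $N$, we have $c(\Omega^{1}_{X})=(1-N)^{-1}$.
The difference of the two sides in (1) is thus a universal multiple of $N^{n}$. The same universal constant is the
coefficient of $k^{n+1}$ in the difference of the two sides of \eqref{eqn:main:3} for a hypersurface of degree $k$
in $\bP$. Hence it is zero.

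Canonically polarized $n$-folds with bounded $K_{X}^{n}$ have finitely many deformation types \cite{KM83}.
So (3) follows from (2).
\end{proof}

\subsection{Families}
Let $\lambda(K_{X/C})=\det R\pi_{*}K_{X/C}$. Theorem~\ref{Mthm:fibration} has the following untwisted form.

\begin{theorem}
Let $X$ be an $(n+1)$-fold immersed in $A\times C$. Suppose that the projection $\pi\colon X\to C$ is surjective
and has finitely many critical points. Then
$$
(n+2)!\,\deg\lambda(K_{X/C})\ \geq\ \sum_{x\in\Sigma_{\pi}}\mu_{x}.
$$
\end{theorem}

\begin{proof}
Apply \eqref{eqn:main:2} with $m=n+1$ to $(X^{(r)},H_{r})$. The total Milnor number is multiplied by $\deg u_{r}$.
By relative Kodaira vanishing and Grothendieck-Riemann-Roch, $\deg V_{n+1}$ is a characteristic number, whose value
at $H=0$ is $\deg\lambda(K_{X/C})$. Divide by $\deg u_{r}$ and let $r\to\infty$.
\end{proof}

In Theorem~\ref{Mthm:abelian} (1), it does not suffice that the Albanese map be finite. A double cover of an abelian
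$n$-fold branched along a smooth ample divisor has $e=2^{n}n!\,\chi(K_{X})$, and $2^{n}n!>(n+1)!$ for $n\geq2$.

\begin{question}
Does $e\leq2^{n}n!\,\chi(K_{X})$ hold for every projective $n$-fold with finite Albanese map?
For $n=2$, this is equivalent by Noether's formula to the Severi inequality \cite{Pa05}.
\end{question}

\end{document}
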